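\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\iC}{\mathrm{i}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Geodesically reversible Finsler manifolds]
      {Geodesically reversible\\
       Finsler $n$-manifolds\\
       of scalar curvature}
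\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Finsler metric has \emph{scalar flag curvature} if its flag curvature
depends only on the flagpole.

It is shown that, on a closed manifold of dimension~$n\ge3$, a geodesically
reversible Finsler metric of scalar flag curvature has the same geodesics as
a Riemannian metric of constant curvature. When the fundamental group is
infinite, no reversibility is needed, and the metric is hyperbolic or locally
Minkowskian up to the addition of a closed $1$-form.

As a corollary, a geodesically reversible Finsler metric of constant flag
curvature on the $n$-sphere is projectively flat for every~$n$. This answers
a question of Bryant, who proved the case~$n=2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

This article answers a question left open by Bryant~\cite{Br06}: Must a
geodesically reversible Finsler metric of constant flag curvature on the
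$n$-sphere be projectively flat? Bryant showed that it must when~$n=2$.
The answer is the same for all~$n$ and, when $n\ge3$, neither the constancy
of the curvature nor the topology of the sphere is needed.

What I prove is a global form of Beltrami's theorem
(Theorem~\ref{thm: main}). A projectively flat Finsler metric is always
geodesically reversible and of scalar flag curvature. On a closed manifold
of dimension~$n\ge3$ the converse holds, and such a metric has the same
geodesics as a Riemannian metric of constant curvature. If the fundamental
group is infinite, scalar flag curvature alone suffices, and it forces the
metric to be the sum of a closed $1$-form and a metric that is either
hyperbolic or locally Minkowskian.

The earlier rigidity theorems prescribe the value or the sign of the
curvature. Akbar-Zadeh~\cite{AZ} showed that a closed Finsler manifold of
constant flag curvature~$K$ is Riemannian if~$K<0$ and locally Minkowskian
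if~$K=0$. Mo and Shen~\cite{MS} showed that, for~$n\ge3$, a closed Finsler
manifold of negative scalar flag curvature is of Randers type.
Kim and Min~\cite{KM} showed that a \emph{reversible} metric of constant
positive flag curvature is Riemannian in every dimension. That result does
not cover the geodesically reversible metrics, among which are the
non-Riemannian examples of~\cite{Br97,Br02}. In another direction,
\'Alvarez Paiva~\cite{AP} and \'Alvarez Paiva and Barbosa Gomes~\cite{APBG}
described the metrics on~$\bbR\bbP^n$ and on compact Euclidean space forms
whose geodesics are assumed in advance to be straight.

The proof divides according to whether there are conjugate points.
If there are, it follows the plan of LeBrun and Mason~\cite{LM02,LM07}:
Blow down the boundary of a bundle of discs over the space of geodesics,
recognize the result as~$\bbC\bbP^n$, and use an antiholomorphic involution
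to straighten the geodesics. They carried this out in complex dimensions~$2$
and~$3$, and Lam~\cite{Lam} extended their correspondence to higher
dimensions for structures near the standard one. The complex structure on
the open disc bundle is described by Mettler~\cite{Me}, who also reports on
related unpublished notes of Bryant. The new step here is to turn the
symplectic form on the space of geodesics into a K\"ahler metric on the
blow-down, which identifies it in all dimensions without any smallness
assumption. If there are no conjugate points, the starting point is the idea,
taken from~\cite{AZ,MS}, that certain bounded tensors satisfy the Jacobi
equation. An integral formula then takes the place of the sign condition on
the curvature.

The basic facts of Finsler geometry used below can be found
in~\cite{BCS,Br02,Sh}.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Structure equations}\label{sec: StrEqs}

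Unless otherwise stated, $M$ is a connected manifold of
dimension~$n=m+1\ge3$, and $F$ is a smooth, strongly convex, not necessarily
reversible Finsler metric on~$M$ whose geodesic flow is complete in both
directions.

\subsection{Jacobi fields}
Let $\pi:\Sigma\to M$ be the unit tangent bundle, $V=\ker\pi'$ its vertical
distribution, $\omega$ the Hilbert form, and $\Psi_t$ the geodesic flow.
Put~$\Omega=-\d\omega$.

The geodesic~$\gamma$ with~$\gamma'(0)=u\in\Sigma$ carries an osculating
inner product~$g$ and a compatible covariant derivative. The contact
plane~$\ker\omega_u$ is the space of normal Jacobi fields along~$\gamma$,
i.e., of solutions of~$J''+RJ=0$. The subspace~$V_u$ is defined
by~$J(0)=0$, and $\Omega(J_1,J_2)=g(J_1,J_2')-g(J_1',J_2)$.

\begin{definition}
The metric~$F$ has \emph{scalar flag curvature} if~$R=K\cdot\mathrm{id}$
for a function~$K$ on~$\Sigma$. It is \emph{geodesically reversible} if
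every geodesic, traversed backwards, is a geodesic up to parametrization.
It is \emph{projectively flat} if~$M$ is covered by charts in which the
geodesics are straight lines.
\end{definition}

From here through~\S\ref{ssec: aspherical}, $F$ has scalar flag curvature.
Let~$E_u$ be the space of parallel normal fields along~$\gamma$, and
let~$S_u$ be the space of solutions of
\be\label{eq: Jacobi}
y''(t)+K(\Psi_tu)\,y(t)=0,
\ee
with the area form~$\eps(y,z)=yz'-y'z$. Let~$v=v(u)\in S_u$ be the solution
with $y(0)=0$ and~$y'(0)=1$. Then $S$ and~$E$ are vector bundles
over~$\Sigma$ of ranks $2$ and~$m$, and
\be
\ker\omega=S\ot E,\qquad \Omega=\eps\ot g,\qquad V=v\ot E.
\ee
I will often write~$ae$ for~$a\ot e$.

The flow acts on $S$ and~$E$, preserving $\eps$ and~$g$. It
identifies~$v(\Psi_tu)$ with the solution~$v_t\in S_u$ that vanishes at~$t$
and has slope~$1$ there. Differentiating the relation $v_t(t)=0$ gives
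\be\label{eq: turning}
\eps\left(v_t,\frac{\d v_t}{\d t}\right)=1.
\ee
Thus the line~$[v_t]\in\bbP(S_u)$ turns strictly monotonically, which
orients~$\bbP(S_u)$. It takes the same value at two times exactly when these
times are conjugate.

\subsection{The space of geodesics}\label{ssec: space}
Let~$\Lambda$ be the space of orbits of a flow box in~$\Sigma$, with
projection~$\lambda$. The objects $S$, $E$, $\eps$, $g$, and~$\Omega$ descend
to~$\Lambda$, and~$T\Lambda=S\ot E$. A \emph{null plane} is a
subspace~$s\ot E_q$, where~$s\subset S_q$ is a line, and a
\emph{null submanifold} is one whose tangent spaces are null planes.
By~\eqref{eq: turning}, the map
\be
j(u)=\bigl(\lambda(u),[v(u)]\bigr)
\ee
is a local diffeomorphism into the circle bundle~$\bbP(S)\to\Lambda$.

Choose a local basis~$(a,b)$ of~$S$ with~$\eps(a,b)=1$ and a local
orthonormal basis~$(e_i)$ of~$E$. Set $a_i=a\ot e_i$ and~$b_i=b\ot e_i$, and
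let~$\tau$ be the fiber coordinate of the line~$[a+\tau b]$. The next fact
is known from the theory of torsion-free path geometries~\cite{Gr}.

\begin{proposition}[Integrability]\label{prop: integrable}
There are unique functions~$k_i$ on~$\Lambda\times\bbR$ such that the vector
fields
\be\label{eq: Di}
D_i=a_i+\tau\,b_i+k_i\,\frac{\partial}{\partial\tau}\qquad(1\le i\le m)
\ee
span an involutive distribution. The~$k_i$ are polynomials in~$\tau$, and
$[D_i,D_j]=\sum_l c_{ij}^lD_l$, where the~$c_{ij}^l$ are polynomials
in~$\tau$. These distributions define a foliation of~$\bbP(S)$ whose leaves
project to null submanifolds, and $j$ carries~$V$ to its tangent
distribution.
\end{proposition}

\begin{proof}
At fixed~$\tau$, write
\[
[a_i+\tau b_i,\,a_j+\tau b_j]
=\sum_l c_{ij}^l\,(a_l+\tau b_l)+\sum_l h_{ij}^l\,b_l\,.
\]
The coefficients are polynomials in~$\tau$. If fields of the
form~\eqref{eq: Di} are involutive on an open set, then, on that set,
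$\sum_l h_{ij}^l b_l=k_jb_i-k_ib_j$ and $[D_i,D_j]=\sum_l c_{ij}^lD_l$.
Since~$m\ge2$, the first equation determines the~$k_i$ and shows that they
are polynomials in~$\tau$.

Now, $j'(V)$ is such an involutive distribution, defined for an open set of
values of~$\tau$ over each point of~$\Lambda$. The bracket relations, being
polynomial in~$\tau$, therefore hold for all~$\tau$. By uniqueness, the
distribution does not depend on the frames, and a second frame
covers~$\tau=\infty$.
\end{proof}

\subsection{The canonical connection}
The following theorem summarizes the local theory of such tensor product
structures. It is due to Bailey and Eastwood~\cite{BE}, who call the null
planes $\alpha$-planes. For the real, smooth case and the flatness criterion,
see also~\cite[\S4.1.3]{CS}.

\begin{theorem}[Bailey-Eastwood]\label{thm: BE}
Suppose that~$T\Lambda=S\ot E$, with ranks $2$ and~$m\ge2$, and that every
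null plane is tangent to a null submanifold. Fix an area form~$\eps$ on~$S$
and a volume density on~$E$.
\begin{enumerate}
\item There are unique connections on $S$ and~$E$ that preserve these data
and induce a torsion-free connection~$\nabla$ on~$T\Lambda$. The
connection~$\nabla$ depends only on the null planes and on the induced
volume density of~$\Lambda$. If this density is multiplied by~$\exp\phi$,
then $\nabla_{ae}(bf)$ changes by $\Upsilon(be)\,af+\Upsilon(af)\,be$,
where~$\Upsilon=\d\phi/(m{+}2)$.
\item There are a symmetric bilinear form~$P$ on~$T\Lambda$ and a
trace-free section~$W$ of~$\mathrm{Sym}^3E^*\ot E$ such that the curvatures
of $S$ and~$E$ are
\be\label{eq: curvature}
\begin{aligned}
R^S(ae,bf)\,c&=P(bf,ce)\,a-P(ae,cf)\,b,\\
R^E(ae,bf)\,h&=P(bf,ah)\,e-P(ae,bh)\,f+\eps(a,b)\,W(e,f,h).
\end{aligned}
\ee
\item If~$W=0$, then~$\Lambda$ is locally isomorphic to the space of lines
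in~$\bbR\bbP^{m+1}$, the null submanifolds corresponding to the families of
lines through a point.
\end{enumerate}
\end{theorem}

This will be applied with the Wronskian~$\eps$ and the volume density
of~$g$. Thus~$\Omega^m$ is parallel, although~$g$ need not be. Decompose~$P$
as
\be
P(ae,bf)=P^+(a,b;e,f)+\eps(a,b)\,A(e,f),
\ee
where $P^+$ is symmetric in each pair and $A$ is skew.
Then~\eqref{eq: curvature} gives
\be\label{eq: RSA}
R^S(ae,af)\,c=-2A(e,f)\,\eps(a,c)\,a
\ee
and, when~$\eps(a,b)=1$,
\be\label{eq: REtrace}
R^E(ae,bf)\,h-R^E(be,af)\,h=2\bigl(W(e,f,h)-A(f,h)\,e-A(e,h)\,f\bigr).
\ee

\begin{lemma}[Null submanifolds]\label{lem: null}
Let~$L$ be a simply connected null submanifold. Then~$L$ is totally
geodesic, and $TL=s\ot E$ for a section~$s$ of~$S$ that is parallel
along~$L$. Under the resulting isomorphism~$TL\simeq E$, the induced
connection is that of~$E$, and its curvature is
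\be\label{eq: nullcurv}
R(e,f)\,h=P(sf,sh)\,e-P(se,sh)\,f.
\ee
\end{lemma}

\begin{proof}
Write~$TL=s\ot E$ locally. Modulo~$TL$, the bracket~$[se,sf]$ equals
$(\nabla_{se}s)\ot f-(\nabla_{sf}s)\ot e$, and it must vanish. Since~$m\ge2$,
the line spanned by~$s$ is parallel along~$L$. By~\eqref{eq: RSA}, this line
bundle is flat, so it has a parallel section. The formula now follows
from~\eqref{eq: curvature}.
\end{proof}

\section{A double fibration}\label{sec: DblFibr}

In this section, $M$ is simply connected and at least one geodesic contains a
pair of conjugate points.

\subsection{Refocusing and periodicity}
For~$K\equiv1$, the two propositions of this subsection correspond to results
in~\cite{Br06} and~\cite[\S2]{BFIMZ}, and the arguments are adapted from
there.

\begin{proposition}[Refocusing]\label{prop: refocus}
The manifold~$M$ is homeomorphic to~$S^n$. There are smooth maps
$T:M\to(0,\infty)$ and~$\alpha:M\to M$ such that every unit speed geodesic
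leaving~$p$ reaches its first conjugate point at time~$T(p)$, and this point
is~$\alpha(p)\ne p$. These arcs from $p$ to~$\alpha(p)$ are embedded and meet
only at their ends. The map $\hat\alpha(u)=\Psi_{T(\pi(u))}(u)$ is a local
diffeomorphism of~$\Sigma$ that covers~$\alpha$ and preserves the oriented
orbits of the flow.
\end{proposition}

\begin{proof}
Let~$U\subset\Sigma$ be the nonempty set on which~$v(u)$ has a positive zero,
let~$T(u)$ be the first one, and put~$\hat\alpha(u)=\Psi_{T(u)}(u)$. The
zeros are simple, so $U$ is open and $T$ is smooth. The orbits near~$u$ and
near~$\hat\alpha(u)$ are parametrized by the same space~$\Lambda$, and the
two corresponding maps~$j$ satisfy $j\circ\hat\alpha=j$. Hence~$\hat\alpha$
is a local diffeomorphism that preserves the oriented orbits and, by
Proposition~\ref{prop: integrable}, preserves~$V$. Since
$\hat\alpha^*\omega=\omega+\d T$, it follows that~$\d T$ vanishes on~$V$.

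Thus~$T$ is constant on each component of~$U\cap\Sigma_p$, and, by continuity
of the solutions of~\eqref{eq: Jacobi}, such a component is closed. So if~$U$
meets~$\Sigma_p$, it contains~$\Sigma_p$. In that case $\hat\alpha$
maps~$\Sigma_p$ to a single fiber~$\Sigma_{\alpha(p)}$, and does so
diffeomorphically because~$m\ge2$.

For such a point~$p$, the map $(t,u)\mapsto\pi(\Psi_tu)$
on~$[0,T(p)]\times\Sigma_p$ descends to the suspension~$S^n$ of~$\Sigma_p$.
It is a local homeomorphism away from the poles because there are no earlier
conjugate points. It is one at the poles because the geodesics leaving~$p$,
and those arriving at~$\alpha(p)$, give polar coordinates. It is therefore a
covering, hence a homeomorphism.

A minimizing geodesic from~$p$ to~$\alpha(p)$ has length at most~$T(p)$ and
so is one of the arcs just described. Thus~$T$ is bounded by the diameter
of~$M$. It is bounded away from zero because~$K$ is bounded. Consequently,
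$U$ is closed as well as open, and~$U=\Sigma$.
\end{proof}

For the rest of this section, $F$ is also geodesically reversible.

\begin{proposition}[Periodicity]\label{prop: periodic}
The map~$\alpha$ is a free involution, $\hat\alpha$ is the map that it
induces on tangent rays, and the geodesic flow is a free circle action.
\end{proposition}

\begin{proof}
Reverse the arcs from $p$ to~$\alpha(p)$, and suppose
that~$\alpha^2(p)\ne p$. Each reversed arc either has~$\alpha^2(p)$ in its
interior or extends to an arc from $\alpha(p)$ to~$\alpha^2(p)$ that has~$p$
in its interior. By Proposition~\ref{prop: refocus}, each alternative occurs
at most once. As there are infinitely many arcs, $\alpha^2(p)=p$.

Since~$\hat\alpha$ covers~$\alpha$ and preserves the oriented orbits,
$\alpha'(u)$ is a positive multiple of~$\hat\alpha(u)$.
Hence~$\hat\alpha^2=\mathrm{id}$, and the orbit of~$u\in\Sigma_p$ closes at
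time~$T(p)+T(\alpha(p))$. It closes no sooner, since neither of its two arcs
has~$p$ in its interior. The minimal period is thus constant on the fibers
and on the orbits. Any two points of~$M$ lie on a geodesic, so it is
constant.
\end{proof}

Now~$\Lambda=\Sigma/S^1$ is a closed manifold, simply connected
because~$\Sigma$ is. The period map acts trivially on~$S\ot E$, hence by a
scalar on~$S$. Therefore the bundles
\be
Z_\bbR=\bbP(S)\quad\subset\quad Z=\bbP(S\ot\bbC)
\ee
are globally defined over~$\Lambda$. The map~$j$ identifies~$Z_\bbR$
with~$\Sigma/\hat\alpha$, which is the bundle of tangent rays of the closed
manifold~$N=M/\alpha$. This gives a double fibration
$N\leftarrow Z_\bbR\to\Lambda$, and the foliation of
Proposition~\ref{prop: integrable} consists of the fibers over~$N$.

The reversal~$u\mapsto-u/F(-u)$ preserves the fibers of~$\pi$ and permutes
the orbits, reversing their orientations. It induces an involution~$\beta$
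of~$\Lambda$. This involution is free, since an orientation-reversing map of
an orbit to itself would have a fixed point. The induced involution
of~$Z_\bbR$ sends a null plane to its image under~$\beta'$. It is projective
on each fiber, because the cross-ratio of four null planes is determined by
their position as subspaces. It therefore extends to an
involution~$\tilde\beta$ of~$Z$ that is holomorphic on the fibers and
exchanges the two halves of~$Z\setminus Z_\bbR$.

\subsection{The twistor space}
In the coordinates of~\S\ref{ssec: space}, allow~$\tau$ to be complex. For
the rest of this section, put $t=\operatorname{Im}\tau$ and
$\partial_1=\partial/\partial(\operatorname{Re}\tau)$, and set
\be
D_0=\partial/\partial\bar\tau,\qquad
D_i=a_i+\tau\,b_i+k_i(\tau)\,\partial_1\,.
\ee
By Proposition~\ref{prop: integrable}, these fields span an involutive
subbundle~$D\subset TZ\ot\bbC$, and~$[D_0,D_i]=0$. Along~$Z_\bbR$, the~$D_i$
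are real and span the tangent spaces of the fibers over~$N$.

Modulo~$D_0$, the bundle~$D$ varies holomorphically along each fiber of~$Z$,
so it is determined by the foliation of~$Z_\bbR$. Hence~$D$ is independent
of the frames and is preserved by~$\tilde\beta$. The fiberwise
conjugation~$\kappa$ carries it to~$\bar D$. Away from~$Z_\bbR$, one
has~$D\cap\bar D=0$, so $D$ is there the $(0,1)$-tangent bundle of a complex
structure.

Let~$B\subset Z$ be the closed disc bundle defined by~$t\ge0$, so
that~$\partial B=Z_\bbR$. Let~$Y$ be the space obtained from~$B$ by
collapsing the fibers of~$\partial B\to N$. It contains~$N$, and
$Y\setminus N$ is the interior of~$B$. Below, $O(t^k)$ denotes $t^k$ times a
function that is smooth on~$B$ up to the boundary. All estimates are made on
finitely many compact coordinate domains that cover~$B$.

\begin{proposition}[Blowing down]\label{prop: blowdown}
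The complex structure on~$Y\setminus N$ extends to make~$Y$ a compact
complex $n$-manifold in which~$N$ is a totally real $C^1$ submanifold. There
is an antiholomorphic involution of~$Y$ whose fixed set is~$N$. The frame
$D_0,\,t^{-1}D_1,\ldots,t^{-1}D_m$ of~$T^{0,1}Y$ and its dual are bounded
with respect to any Hermitian metric on~$Y$.
\end{proposition}

\begin{proof}
Identify~$\partial B$ with the unit sphere bundle of some Riemannian metric
on~$N$. For~$w\in\partial B$, let~$\xi_w$ be the vector that is tangent to
the boundary of the disc through~$w$ and projects to~$w\in TN$. Choose
collar coordinates~$(w,r)$ on~$B$ such that, at~$r=0$, the
vector~$\partial/\partial r$ is~$\iC\,\xi_w$ in the complex structure of that
disc. The map~$(w,r)\mapsto rw$ identifies a neighborhood of~$N$ in~$Y$ with
a neighborhood of the zero section in~$TN$. This makes~$Y$ a smooth manifold
and~$B\to Y$ a smooth map.

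Let~$x$ be local coordinates on~$N$, let~$(x,y)$ be the induced coordinates
on~$TN$, and regard~$z=x+\iC y$ as a $\bbC^n$-valued function on~$B$.
Along~$\partial B$, one has $D_0z=0$ by the choice of collar, and
$D_iz=D_i\bar z=0$. Since~$D_i$ is tangent to~$\partial B$, also
$D_0D_iz=D_iD_0z=0$ there. Thus
\be
D_0z=O(t),\qquad t^{-1}D_iz=O(t).
\ee
In the same way, along~$\partial B$,
\be
D_0\bar z=\partial_1x,\qquad
t^{-1}D_i\bar z=-2\iC\,D_0D_i\bar z=-2\iC\,D_i(\partial_1x).
\ee
These $n$ vectors are linearly independent, because~$\partial_1x$ is a
positive multiple of~$w$ and the~$D_i$ span the tangent space to the sphere
of directions.

This proves the assertion about the frame, and it shows that, near~$N$,
$D$ is spanned by fields
$\partial/\partial\bar z^k+\sum_l\mu_k^l\,\partial/\partial z^l$
with~$\mu_k^l=O(t)$. Each~$\mu_k^l$ is $r$ times a smooth function
of~$(w,r)$, hence is a Lipschitz function of~$(x,y)$ that vanishes on~$N$.
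So the complex structure extends to a Lipschitz almost complex structure
on~$Y$ for which~$N$ is totally real.

By a theorem of Hill and Taylor~\cite{HT}, a Lipschitz almost complex
structure whose Nijenhuis tensor vanishes almost everywhere has local
holomorphic coordinates of class~$C^1$. Thus~$Y$ is a complex manifold.

Finally, $\kappa\circ\tilde\beta$ preserves~$B$ and each fiber
of~$\partial B\to N$. It is antiholomorphic in the interior, where it has no
fixed points because it covers~$\beta$. It induces a continuous involution
of~$Y$, and this is antiholomorphic everywhere, since a $C^1$ submanifold of
positive codimension is removable for continuous holomorphic functions.
\end{proof}

\subsection{A K\"ahler metric}
The pullback of~$\Omega$ to~$B$ is positive in all directions except those
along the discs, and it is singular along~$N$ as a form on~$Y$. Both defects
can be repaired.

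\begin{proposition}\label{prop: Kahler}
The complex manifold~$Y$ is K\"ahler.
\end{proposition}

\begin{proof}
Choose a smooth section of the interior of~$B\to\Lambda$. On each disc,
let~$\zeta$ be a conformal map onto the unit disc that vanishes at this
section, and put~$\varphi=|\zeta|^2-1$. Then~$\varphi$ is smooth on~$B$, it
vanishes on~$\partial B$, and~$\varphi_{\tau\bar\tau}>0$ up to the boundary.

The fields $D_0$, $\bar D_0$, $D_i$, and~$t^{-1}(D_i-\bar D_i)$ form a smooth
frame of~$TB\ot\bbC$ up to the boundary. On them, $\db\varphi$ takes the
values $D_0\varphi$, $0$, $D_i\varphi$, and~$t^{-1}D_i\varphi$.
Since~$D_i\varphi=0$ on~$\partial B$, the form~$\db\varphi$ extends smoothly
to~$B$ and vanishes on the fibers of~$\partial B\to N$. In particular,
$\chi=\iC\,\partial\db\varphi$ is smooth on~$B$. Because~$\chi$ has
type~$(1,1)$,
\be
\chi(D_i,\bar D_l)=\chi(D_i-\bar D_i,\bar D_l)=O(t)
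\qquad(i\ge1,\ l\ge0).
\ee
The form~$\Omega=\eps\ot g$ vanishes on~$D$, so it too has type~$(1,1)$. It
annihilates~$D_0$, and $\iC\,\Omega(D_i,\bar D_j)=2t\,\delta_{ij}$.

For a constant~$\nu>0$, set~$\Theta=\Omega+\nu\chi$. In the frame
$D_0,\,t^{-1}D_i$, the Hermitian matrix of~$\Theta$ is
\be
\begin{pmatrix}
\nu\,\varphi_{\tau\bar\tau}&\nu\,O(1)\\[2pt]
\nu\,O(1)&t^{-1}\bigl(2\delta_{ij}+\nu\,O(1)\bigr)
\end{pmatrix}.
\ee
Fix~$\nu$ so small that this matrix is uniformly positive definite. By
Proposition~\ref{prop: blowdown}, $\Theta$ then dominates a Hermitian form
of~$Y$ on~$Y\setminus N$. It grows at most like the reciprocal of the
distance to~$N$, so it is integrable on~$Y$.

It remains to find continuous potentials near~$N$. Over a small open set
in~$N$, the boundary~$\partial B$ is a copy of a part of~$\Sigma$, on
which~$\Omega=-\d\omega$. The homotopy formula in the collar
extends~$-\omega$ to a primitive of~$\Omega$. Adding
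$\nu\operatorname{Re}(\iC\,\db\varphi)$ gives a real primitive~$\eta$
of~$\Theta$ that is smooth on~$B$ and vanishes on the fibers
of~$\partial B\to N$. Thus $\eta(D_i)=O(t)$, and $\eta$ is a bounded form
on~$Y$.

A function that cuts off at distance~$\delta$ from~$N$ can be chosen with
differential of $L^1$-norm at most a constant times~$\delta^{n-1}$. Hence
$\d\eta=\Theta$ holds across~$N$ in the sense of currents. In particular,
$\db\eta^{0,1}=0$. Solve~$\db\psi=\eta^{0,1}$ in a coordinate ball. The right
hand side is bounded, so~$\psi$ is continuous by elliptic regularity, and
$\Theta=\iC\,\partial\db(2\operatorname{Im}\psi)$.

Thus~$Y$ is covered by open sets that carry continuous, strictly
plurisubharmonic functions with pluriharmonic differences. By Richberg's
regularization theorem~\cite{Ri}, in the form given by Varouchas~\cite{Va},
a compact complex manifold with this property is K\"ahler.
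\end{proof}

\subsection{Geodesic reversibility implies projective flatness}

\begin{proposition}\label{prop: sphere}
There is a diffeomorphism~$M\to S^n$ that carries the geodesics to the great
circles and~$\alpha$ to the antipodal map.
\end{proposition}

\begin{proof}
Since~$Y\setminus N$ is homotopy equivalent to~$\Lambda$ and~$N$ has
codimension at least~$2$, the manifold~$Y$ is simply connected.
So~$H^2(Y)$, with integer coefficients, is torsion-free. The Thom
isomorphism gives $H^k(Y,N)=H^k(B,\partial B)=H^{k-2}(\Lambda)$. Because~$N$
is doubly covered by a sphere of dimension at least~$3$, one has $H^1(N)=0$
and~$H^2(N)=\bbZ_2$. The sequence of the pair therefore reads
\be
0\longrightarrow\bbZ\longrightarrow H^2(Y)\longrightarrow\bbZ_2
\longrightarrow H^1(\Lambda)=0.
\ee
Hence~$H^2(Y)$ is infinite cyclic, and the Thom class is twice a
generator~$h$.

Let~$\Pi:Z\to Y$ be the blow-down on~$B$ and its composition
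with~$\tilde\beta$ on the other half of~$Z$. This map is continuous. Its
restriction~$\ell_q$ to a fiber~$Z_q\simeq\bbC\bbP^1$ is holomorphic off the
equator, hence everywhere. The two hemispheres are mapped onto the discs over
$q$ and~$\beta(q)$, so~$\la h,\ell_q\ra=1$.

On each closed half of~$Z$, the derivative of~$\Pi$ induces a bundle map
\be\label{eq: tangentiso}
(TZ\ot\bbC)/D\longrightarrow\Pi^*\bigl((TY\ot\bbC)/T^{0,1}Y\bigr).
\ee
The two maps agree along~$Z_\bbR$, where $TZ\ot\bbC$ is spanned by $D_0$
and~$TZ_\bbR$. The resulting map is clearly an isomorphism off~$Z_\bbR$. It
is also one along~$Z_\bbR$, since $Z_\bbR\to N$ is a submersion and $N$ is
totally real. On~$Z_q$, the left side of~\eqref{eq: tangentiso} contains
$T^{1,0}Z_q=\mathcal O(2)$, with quotient~$\mathcal O(1)\ot E_q$. Thus
$\la c_1(Y),\ell_q\ra=m+2=n+1$, that is,
\be
c_1(Y)=(n+1)\,h.
\ee

A K\"ahler class is a multiple of~$h$, and the multiple is positive
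since~$\ell_q$ has positive area. By Kodaira's theorem, $h$ is the Chern
class of an ample line bundle. Kobayashi and Ochiai~\cite{KO} proved that a
compact complex $n$-manifold whose first Chern class is $n{+}1$ times that of
an ample line bundle is~$\bbC\bbP^n$. So~$Y=\bbC\bbP^n$, and each~$\ell_q$ is
a projective parametrization of a line.

An antiholomorphic involution of~$\bbC\bbP^n$ with a fixed point is the
standard conjugation in suitable coordinates. Thus~$N$ is identified
with~$\bbR\bbP^n$ by a $C^1$ diffeomorphism. The geodesic~$q$ of~$N$ is the
intersection of~$N$ with the line~$\ell_q$, so it is a real line.

The identification is in fact smooth. The map~$\Pi:Z\to\bbC\bbP^n$ is smooth
off~$Z_\bbR$, and on each fiber it is determined by its values at three
nonreal points. So it is smooth on~$Z$, and it induces a smooth map on the
base of the submersion~$Z_\bbR\to N$. Passing to universal covers completes
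the proof.
\end{proof}

\section{Absence of conjugate points}\label{sec: NoConj}

In this section, $M$ is closed and there are no conjugate points. No kind of
reversibility is assumed.

\subsection{Invariant tensors}
An \emph{invariant tensor} is a smooth, flow-invariant section over~$\Sigma$
of a tensor bundle built from $S$ and~$E$. It defines a tensor on each local
space of geodesics. By the uniqueness in Theorem~\ref{thm: BE}, the tensors
$P^+$, $A$, and~$W$ are invariant, and~$\nabla$ takes invariant tensors to
invariant tensors.

Let~$\cE$ denote any tensor bundle built from~$E$ alone, with the inner
product given by~$g$. Call an invariant section of~$S^*\ot\cE$ \emph{linear}.
The covariant derivative of an invariant section of~$\cE$ is linear; examples
are $\nabla g$ and~$\nabla A$.

\begin{lemma}[The ends of a geodesic]\label{lem: ends}
As~$t\to\pm\infty$, the line~$[v_t]$ converges to a line~$s_\pm\subset S_u$.
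An invariant section of~$\mathrm{Sym}^kS^*\ot\cE$ with~$k\ge1$, regarded as a
polynomial on~$S_u$, is bounded on the curve~$v_t$ and vanishes on $s_+$
and~$s_-$.
\end{lemma}

\begin{proof}
Let~$(\rho,\vartheta)$ be the polar coordinates of~$v_t$ with respect to a
unimodular basis of~$S_u$. By~\eqref{eq: turning}, $\vartheta'=\rho^{-2}$.
Since there are no conjugate points, $\vartheta$ ranges over an open interval
of length at most~$\pi$. So the limits exist and $\rho^{-2}$ is integrable,
whence~$\rho$ is unbounded on both half-lines. The norm of the polynomial
at~$v_t$ is the value at~$\Psi_tu$ of a continuous function on the compact
manifold~$\Sigma$. The lemma follows by homogeneity.
\end{proof}

\subsection{An integral formula}
For a linear tensor~$\Phi$, define an invariant section~$\delta\Phi$
of~$E^*\ot\cE$ by
\be
\delta\Phi(e)=(\nabla_{ae}\Phi)(b)-(\nabla_{be}\Phi)(a),
\qquad\text{where }\eps(a,b)=1.
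\ee

\begin{proposition}\label{prop: Bochner}
Every linear tensor~$\Phi$ satisfies~$\delta\Phi=0$.
\end{proposition}

\begin{proof}
Let~$G$ be the invariant section of~$E\ot\cE^*$ that is $g$-dual
to~$\delta\Phi$. Define an invariant section of~$S\ot E$ by
\[
\xi=a\ot G\bigl(\Phi(b)\bigr)-b\ot G\bigl(\Phi(a)\bigr).
\]
On a local space of geodesics, its divergence with respect to the parallel
volume form~$\Omega^m$ is the trace of~$\nabla\xi$, namely
\[
\operatorname{div}\xi=|\delta\Phi|^2
+\sum_i g\Bigl(e_i,\ (\nabla_{ae_i}G)\bigl(\Phi(b)\bigr)
                  -(\nabla_{be_i}G)\bigl(\Phi(a)\bigr)\Bigr).
\]
Both $\Phi$ and~$\nabla G$ are linear. Evaluate at a point, using a basis
with~$a\in s_+$. Lemma~\ref{lem: ends} shows that each term of the sum
vanishes. Thus~$\operatorname{div}\xi=|\delta\Phi|^2$.

The contraction~$\sigma$ of~$\xi$ with~$\Omega^m$ is a $(2m{-}1)$-form
on~$\Sigma$ that is basic for the flow, and
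$\d\sigma=(\operatorname{div}\xi)\,\Omega^m$. The
form~$\Omega\wedge\sigma$ is basic of degree~$2m{+}1$, so it is zero. By
Stokes' theorem,
\[
\int_\Sigma|\delta\Phi|^2\,\omega\wedge\Omega^m
=\int_\Sigma\omega\wedge\d\sigma
=-\int_\Sigma\Omega\wedge\sigma=0.
\]
Since~$\omega\wedge\Omega^m$ is a volume form, $\delta\Phi=0$.
\end{proof}

\begin{corollary}\label{cor: A=0}
The tensor~$A$ vanishes wherever some linear tensor~$\Phi$ does not.
\end{corollary}

\begin{proof}
On the open set where~$\Phi\ne0$, Lemma~\ref{lem: ends} shows that
$s_+=s_-=\ker\Phi$, so this is a smooth line bundle~$s$. By
Proposition~\ref{prop: Bochner}, the expression
$Q(a,b)=(\nabla_{ae}\Phi)(b)$ is symmetric in $a$ and~$b$ for each~$e$.

Let~$u$ be a recurrent point of this open set, and take a unimodular
basis~$(a,b)$ of~$S_u$ with~$b\in s$. Then $v_t=y(t)\bigl(a+\tau(t)\,b\bigr)$,
with~$\tau(t)\to\infty$ as~$t\to\infty$. The number $|y(t)|\,|\Phi(a)|$ is
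the value of the continuous function~$|\Phi(v)|$ at~$\Psi_tu$. By recurrence,
$|y(t_k)|\to|y(0)|\ne0$ for some sequence~$t_k\to\infty$. However,
\[
Q(v_t,v_t)=y^2\bigl(Q(a,a)+2\tau\,Q(a,b)+\tau^2\,Q(b,b)\bigr)
\]
is bounded. Hence~$Q(\cdot,b)=0$.

Recurrent points are dense by Poincar\'e's theorem, so every covariant
derivative of~$\Phi$ annihilates~$s$ throughout the open set.
Differentiating~$\Phi(s)=0$ now shows that~$s$ is parallel. Thus~$R^S$
preserves~$s$, and~\eqref{eq: RSA}, with $c\in s$ and~$a\notin s$,
gives~$A=0$.
\end{proof}

\subsection{Vanishing of the curvature}

\begin{lemma}[The parallel case]\label{lem: parallel}
Suppose that $\nabla g$ and~$\nabla A$ vanish on all of~$\Sigma$. Then $A=0$,
and $P^+=p\ot g$ for a parallel quadratic form~$p$ on~$S$ with~$p(v,v)>0$.
\end{lemma}

\begin{proof}
The endomorphism $R^E(ae,af):h\mapsto P(af,ah)\,e-P(ae,ah)\,f$ is skew.
Taking $h=e$ and~$f\perp e$ gives~$P(af,ae)=0$. Hence~$P^+=p\ot g$ for
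some~$p$.

Define~$\hat p\in\mathfrak{sl}(S)$ by $\hat p(c)=p(b,c)\,a-p(a,c)\,b$,
where~$\eps(a,b)=1$. By~\eqref{eq: curvature}, $R^S$ is the sum
of~$\Omega\ot\hat p$ and a term built from the parallel tensors $\eps$
and~$A$. Since~$\Omega$ is parallel, the second Bianchi identity
gives~$\Omega\wedge\nabla\hat p=0$. As~$\dim\Lambda\ge4$, it follows
that~$\nabla\hat p=0$.

Each fiber~$\Sigma_x$ projects locally to null submanifolds, so
Lemma~\ref{lem: null} applies to it, with~$s$ a multiple of~$v$. It shows
that~$g$ defines a Riemannian metric on~$\Sigma_x$ of constant sectional
curvature~$p(s,s)$. Because~$\Sigma_x$ is a sphere of dimension at least~$2$,
this curvature is positive.

Finally, the parallel endomorphism~$\hat p\ne0$ commutes with the values
of~$R^S$. If~$A$ were nonzero, then, by~\eqref{eq: RSA}, these values would
span~$\mathfrak{sl}(S)$, which has trivial center. So~$A=0$.
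\end{proof}

\begin{proposition}\label{prop: flat}
The tensors $A$ and~$W$ vanish, and $F$ is projectively flat.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor: A=0}, both $\nabla g$ and~$\nabla A$ vanish on the
open set where~$A\ne0$. The function~$|A|$ is then locally constant on this
set, which is therefore closed as well. If it were nonempty, it would be all
of~$\Sigma$, contrary to Lemma~\ref{lem: parallel}. Thus~$A=0$.

Next, apply Proposition~\ref{prop: Bochner} to~$\Phi=\nabla g$. It gives
$\nabla^2_{ae,\,bf}\,g=\nabla^2_{be,\,af}\,g$. Adding the same equation with
$e$ and~$f$ exchanged shows that $R^E(ae,bf)-R^E(be,af)$ annihilates~$g$.
By~\eqref{eq: REtrace}, the expression $g\bigl(W(e,f,h),k\bigr)$ is skew in
$h$ and~$k$. It is also symmetric in $f$ and~$h$, so it is zero.

By Theorem~\ref{thm: BE}, the double fibration of~$\Sigma$ over $M$
and~$\Lambda$ is now locally isomorphic to that of the flag manifold
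of~$\bbR\bbP^n$. That is, for each~$u\in\Sigma$, there are coordinates
near~$\pi(u)$ in which the geodesics with directions near~$u$ are straight.
Consequently, the projectively invariant tensors of Weyl and Douglas vanish
near every~$u$. By Douglas' theorem (see \cite{Do} or~\cite{Sh}), a spray in
dimension at least~$3$ for which both tensors vanish is projectively flat.
\end{proof}

\section{Classification}\label{sec: Classification}

\subsection{Metrics without conjugate points}\label{ssec: aspherical}
I will use the following elementary observation. Regard the Hilbert forms of
two Finsler metrics $F$ and~$F_0$ as forms on the bundle of tangent rays.
If~$\Omega=\Omega_0$, then $\omega-\omega_0$ is closed and vanishes on the
fibers, so it is the pullback of a closed $1$-form~$\theta$ on~$M$. In that
case,~$F=F_0+\theta$.

\begin{proposition}\label{prop: aspherical}
Suppose that~$M$ is closed and that there are no conjugate points. Then the
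universal cover of~$M$ is diffeomorphic to~$\bbR^n$, and $F=F_0+\theta$,
where~$\theta$ is a closed $1$-form and $F_0$ is either a Riemannian metric
of constant negative curvature or a locally Minkowskian metric with the same
geodesics as a flat Riemannian metric.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop: flat}, the universal cover~$\tilde M$ has a
developing map to~$S^n$ that carries geodesics into great circles, and
$\Gamma=\pi_1(M)$ acts by projective transformations. Along a geodesic, the
developing map identifies~$\bbP(S_u)$ with a projective line in such a way
that~$[v_t]$ corresponds to the point~$\gamma(t)$. So each geodesic is mapped
bijectively onto an open arc of length at most~$\pi$, whose ends correspond
to~$s_\pm$. Any two points of~$\tilde M$ lie on a geodesic. Hence~$\tilde M$
is identified with a convex open set~$C\subset S^n$ that contains no pair of
antipodal points.

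\emph{Case 1: $C$ is not a hemisphere.}
The largest linear subspace contained in the closed cone over~$C$ then has
dimension at most~$n-1$. A geodesic with~$s_+=s_-$ has its ends in this
subspace, so~$s_+\ne s_-$ on a dense subset of~$\Sigma$. By
Lemma~\ref{lem: ends}, $\nabla g=0$, and Lemma~\ref{lem: parallel} applies.

The nonzero parallel form~$p$ vanishes on~$s_\pm$, so it has
signature~$(1,1)$ somewhere, hence everywhere. Since~$p(v_t,v_t)>0$ for
all~$t$, the lines $s_+$ and~$s_-$ are its two distinct isotropic lines, and
they depend smoothly on~$u$. Thus~$C$ is properly convex and has smooth
boundary. By a theorem of Benz\'ecri~\cite{Be}, a properly convex domain with
$C^2$ boundary that admits a cocompact discrete group of projective
automorphisms is an ellipsoid. So~$M$ has a hyperbolic metric~$F_0$ with the
same geodesics as~$F$.

The ratio~$\Omega^m/\Omega_0^m$ is a continuous function that is constant on
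geodesics. The geodesic flow of~$F_0$ has a dense orbit, so this ratio is
constant, and $F$ and~$F_0$ have the same connection~$\nabla$. The preceding
argument applies to~$F_0$ too, so $\Omega_0=\eps\ot g_0$ for a parallel,
positive definite form~$g_0$ on~$E$. The endomorphisms~$R^E(ve,vf)$
span~$\mathfrak{so}(g)$ and annihilate~$g_0$. Hence~$g_0$ is a constant
multiple of~$g$. After rescaling~$F_0$, one has~$\Omega=\Omega_0$, and
therefore~$F=F_0+\theta$.

\emph{Case 2: $C$ is a hemisphere.}
Then~$C=\bbR^n$, the group~$\Gamma$ acts affinely, and $s_+=s_-=s$ is the
point at infinity of each line. The oriented lines with a given direction
form a null submanifold~$L\simeq\bbR^m$, with~$TL=s\ot E$. By
Lemma~\ref{lem: ends}, $P$ vanishes on~$TL\times TL$, and~$g$ is parallel
along~$L$. By Lemma~\ref{lem: null}, the connection induced on~$L$ is flat
and preserves a metric~$g_L$ that represents the conformal class of~$g$.

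Compare this with the connection~$\nabla^0$ of a Euclidean metric
on~$\bbR^n$, with symplectic form~$\Omega_0$. On~$L$, the
connection~$\nabla^0$ is invariant under the full Euclidean group
of~$\bbR^m$, so it is the standard one. By Theorem~\ref{thm: BE},
\[
\nabla_xy-\nabla^0_xy=\Upsilon(x)\,y+\Upsilon(y)\,x
\qquad\text{for }x,y\in TL,
\]
where~$\Upsilon$ is a nonzero constant multiple
of~$\d\log(\Omega^m/\Omega_0^m)$. The developing map~$L\to\bbR^m$ of the flat
connection~$\nabla$ therefore takes lines into lines. Since~$m\ge2$, it is
projective, and, being defined on all of~$\bbR^m$, it is affine.
Consequently, $\Upsilon$ vanishes on~$TL$ and $g_L$ has constant
coefficients.

Thus the translations of~$\bbR^n$ preserve both~$\Omega^m$ and the conformal
class of~$g$. These determine~$\Omega$, so translations preserve~$\Omega$. By
the observation above, $F(x,y)=F_0(y)+\theta_x(y)$, where~$F_0(y)=F(0,y)$ and
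$\theta$ is a $1$-form. Since $F$ and~$F_0$ have the same
geodesics,~$\d\theta=0$.

The norm~$F_0(y)+F_0(-y)$ is $\Gamma$-invariant. So the linear parts
of~$\Gamma$ have compact closure, and $\Gamma$ preserves a Euclidean metric.
Each element of this closure changes~$F_0$ by a linear form. Replacing~$F_0$
by its average makes both $F_0$ and~$\theta$ descend to~$M$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm: main}
Let~$F$ be a Finsler metric on a closed, connected manifold~$M$ of
dimension~$n\ge3$. The following conditions are equivalent:
\begin{enumerate}
\item $F$ is geodesically reversible and has scalar flag curvature.
\item $F$ is projectively flat.
\item $F$ has the same geodesics as a Riemannian metric on~$M$ of constant
sectional curvature.
\end{enumerate}
Moreover, if~$\pi_1(M)$ is infinite and $F$ has scalar flag curvature, then
these conditions hold automatically, and $F$ is the sum of a closed $1$-form
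and a metric that is either Riemannian of constant negative curvature or
locally Minkowskian.
\end{theorem}

\begin{proof}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are classical. Suppose
that~$F$ has scalar flag curvature.

If there are no conjugate points, then Proposition~\ref{prop: aspherical}
shows that~$\pi_1(M)$ is infinite and that~$F$ has the stated form. Adding a
closed $1$-form does not change the geodesics, so~(3) holds.

If there are conjugate points, then~$\pi_1(M)$ is finite, by
Proposition~\ref{prop: refocus} applied to the universal cover. Assume~(1).
By Proposition~\ref{prop: sphere}, the universal cover is~$S^n$, with the
great circles as geodesics. The deck transformations commute with~$\alpha$
and preserve the great circles, so they are projective. A finite group of
projective transformations of~$S^n$ preserves the round metric defined by
some inner product on~$\bbR^{n+1}$. This metric descends to~$M$ and
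gives~(3).
\end{proof}

\subsection{Constant curvature}

\begin{corollary}\label{cor: constant}
For every~$n\ge2$, a geodesically reversible Finsler metric on~$S^n$ with
$K\equiv1$ is projectively flat. Up to diffeomorphism, it belongs to the
$n$-parameter family that Bryant~\cite{Br97,Br02} associates to the quadrics
in~$\bbC\bbP^n$ without real points.
\end{corollary}

\begin{proof}
The case~$n=2$ is the theorem of~\cite{Br06}. For~$n\ge3$, apply
Proposition~\ref{prop: sphere}. Here~$T\equiv\pi$, so $\hat\alpha=\Psi_\pi$
preserves~$\omega$, and~$\alpha$ is an isometry. Thus~$F$ descends to a
metric on~$\bbR\bbP^n$ with~$K\equiv1$ whose geodesics are the lines. It is
shown in~\cite{Br02} that such metrics are exactly the members of the stated
family.
\end{proof}

\begin{remark}[The hypotheses]
The bound~$n\ge3$ in Theorem~\ref{thm: main} is needed, since every Finsler
surface has scalar flag curvature. Geodesic reversibility is needed when the
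fundamental group is finite, since there are Katok metrics
on~$S^n$ that have~$K\equiv1$ and geodesics that do not close
(see \cite{Zi} and~\cite{BFIMZ}). Nor can the conclusion on~$S^n$ be
strengthened to a finite-dimensional classification, since the reversible
solutions of Hilbert's fourth problem on the sphere depend on an arbitrary
function~\cite{Sz}.
\end{remark}

\begin{remark}[Noncompact manifolds]
Section~\ref{sec: DblFibr} assumes only completeness and the existence of one
pair of conjugate points, and there compactness is a conclusion.
Section~\ref{sec: NoConj} uses compactness in an essential way. Nothing is
claimed here about noncompact manifolds without conjugate points.
\end{remark}

\end{document}
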